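\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Biharmonic hypersurfaces in space forms]{Biharmonic hypersurfaces in space forms have constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every biharmonic hypersurface of a sphere has constant mean curvature, in every dimension. This is the hypersurface case of the Balmu\c s--Montaldo--Oniciuc conjecture. More generally, a nondegenerate hypersurface of a space form of any curvature and any signature has constant mean curvature whenever its mean curvature vector is an eigenvector of the rough Laplacian. The result is local and needs no assumption on the principal curvatures. The main step is a rigidity theorem for the complex solutions of the overdetermined system of ordinary differential equations of Koiso and Urakawa.
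\end{abstract}

\maketitle

\section{Introduction}

Let $\overline M^{n+1}(K)$ be a Riemannian or pseudo-Riemannian manifold of constant sectional curvature $K$. By a \emph{hypersurface} we mean a connected, smooth, immersed hypersurface $M^n$ with nondegenerate induced metric. Let $\nu$ be a local unit normal and put
\[
\varepsilon=\ip\nu\nu=\pm1,\qquad A=-\overline\nabla\nu,\qquad \tau=\tr A,\qquad \mathbf H=\frac{\varepsilon\tau}{n}\,\nu .
\]
We say that $M$ has constant mean curvature (CMC) if $\tau$ is locally constant, and that $M$ is minimal if $\tau=0$. Write $\Delta=\tr\nabla^2$ on functions and $\overline\Delta=\tr\overline\nabla^2$ on vector fields along $M$. We study the equation
\begin{equation}\label{eq:main}
\overline\Delta\mathbf H+\alpha\mathbf H=0,\qquad \alpha\in\R\ \text{constant}.
\end{equation}
For $\alpha=nK$ it says that $M$ is \emph{biharmonic}.

\subsection*{Previous results}
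Chen \cite{Chen} conjectured that biharmonic submanifolds of Euclidean space are minimal. Koiso and Urakawa \cite{KU} proved this for hypersurfaces with simple principal curvatures and an irreducible principal frame. These hypotheses were removed in 2026. The Euclidean hypersurface case was settled by Abraham (see the account in \cite{FHY1}). Fu, Hong and Yang \cite{FHY1} and Wang \cite{W} proved that biharmonic hypersurfaces of Riemannian space forms with $K\le0$ are minimal. Wang's theorem also gives minimality for \eqref{eq:main} in all Riemannian space forms when $\alpha\le 0$. For $K\le0$, an extension to submanifolds with parallel normalized mean curvature vector is given in \cite{FHY2}.

Spheres do contain nonminimal biharmonic hypersurfaces, for example
\begin{equation}\label{eq:examples}
\Sp^n(1/\sqrt2)\qquad\text{and}\qquad \Sp^p(1/\sqrt2)\times\Sp^{n-p}(1/\sqrt2)\quad(2p\ne n)
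\end{equation}
in the unit sphere $\Sp^{n+1}$. Balmu\c s, Montaldo and Oniciuc \cite{BMO1} conjectured that all biharmonic submanifolds of spheres are CMC. For hypersurfaces this was known for $n\le5$ \cite{CMO,BMO2,GLV,FHZ}. In higher dimensions it was known under additional hypotheses, such as having at most three distinct principal curvatures \cite{Fu,AFO}, or constant scalar curvature and at most six distinct principal curvatures \cite{FH}. The best general result is that a non-CMC biharmonic hypersurface of $\Sp^{n+1}$ must satisfy
\[
|\mathbf H|^2<\frac{4(n-1)}{n(n+8)},
\]
see \cite{FHY1} and also \cite{W}. The conjecture is recorded as open in \cite{FHY1}.

In indefinite signature, Arvanitoyeorgos and Kaimakamis \cite{AK} conjectured that hypersurfaces of pseudo-Euclidean spaces satisfying \eqref{eq:main} are CMC. To our knowledge, this and its analogue for $K\neq0$ were known only in low dimensions or under additional curvature hypotheses; see \cite{YLD1,YLD2} and the references there.

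\subsection*{New results}

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $K,\alpha\in\R$, and let $\overline M^{n+1}(K)$ have any signature. Every hypersurface of $\overline M^{n+1}(K)$ satisfying \eqref{eq:main} has constant mean curvature. More precisely, $M$ satisfies \eqref{eq:main} if and only if either $M$ is minimal, or $M$ is CMC and $\varepsilon\tr A^2=\alpha$.
\end{theorem}

This proves the Balmu\c s--Montaldo--Oniciuc conjecture for hypersurfaces and the Arvanitoyeorgos--Kaimakamis conjecture, in all dimensions.

\begin{corollary}\label{cor:sphere}
A nonminimal hypersurface of $\Sp^{n+1}$ is biharmonic if and only if it is CMC and $|A|^2=n$. Such a hypersurface has constant scalar curvature. If its sectional curvature is nonnegative, it is locally congruent to one of the hypersurfaces \eqref{eq:examples}.
\end{corollary}

\begin{corollary}\label{cor:minimal}
If $\varepsilon K\le0$, every biharmonic hypersurface of $\overline M^{n+1}(K)$ whose shape operator has only real eigenvalues is minimal.
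\end{corollary}

The Riemannian case of Corollary \ref{cor:minimal} is the known result quoted above, and it contains the main theorem of \cite{KU}. The corollary also covers, for example, all spacelike hypersurfaces of Minkowski and de Sitter spaces. We do not treat higher codimension, and we do not classify the CMC hypersurfaces of $\Sp^{n+1}$ with $|A|^2=n$.

The core of the proof is the following statement.

\begin{theorem}\label{thm:ode}
Let $m\ge1$ and $a,c\in\C$. Let $\lambda_j,\mu_j$ $(1\le j\le m)$ be smooth complex-valued functions on an open interval, and define $k$ by
\begin{equation}\label{eq:trace}
\textstyle\sum_j\lambda_j=-3k .
\end{equation}
Suppose that
\begin{align}
\lambda_j'&=(\lambda_j-k)\mu_j,\label{eq:lam}\\
\mu_j'&=\mu_j^2+k\lambda_j+c,\label{eq:mu}\\
k''-k'\textstyle\sum_j\mu_j&=k\bigl(k^2+\textstyle\sum_j\lambda_j^2-a\bigr).\label{eq:k}
\end{align}
Then $k$ is constant.
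\end{theorem}

For real functions and $a=(m+1)c$, this is the system of \cite[Proposition 4.7]{KU}. The papers \cite{FHY1,W} continue its real solutions and use a monotonicity that depends on the sign of $k^2+\sum\lambda_j^2-a$. On the sphere this sign is not controlled. We argue algebraically instead.

Equations \eqref{eq:trace}--\eqref{eq:mu} form a polynomial autonomous system, so the solution is analytic. Assume that $0$ lies in the interval, and let
\[
F=\C(\lambda_1,\dots,\lambda_m,\mu_1,\dots,\mu_m)
\]
be the field generated by the solution inside the field of meromorphic germs at $0$. It is closed under differentiation. Suppose $k$ is not constant. In Section \ref{sec:poles} we show that $\trdeg_\C F\ge2$, because $k$ cannot have a pole on an algebraic curve. In Section \ref{sec:surface} we show that $\trdeg_\C F\le1$. Together these prove Theorem \ref{thm:ode}. Section \ref{sec:geometry} contains the geometry, including a separate argument for the case where $\nabla\tau$ is lightlike.

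The tools are classical. Section \ref{sec:poles} is a leading-order analysis in the style of Kovalevskaya and Painlev\'e. Section \ref{sec:surface} uses Darboux's method of invariant polynomials, and Lemma \ref{lem:extreme} is modelled on Birkhoff's observation about the extreme coefficients of a polynomial integral of a geodesic flow. The integrating factors $f_j$ also appear in \cite{FHY1,W}, and the auxiliary curve of Section \ref{sec:surface} is suggested by the profile curves of cohomogeneity one hypersurfaces, as in \cite{MOR}.

\section{The solution does not lie on an algebraic curve}\label{sec:poles}

\begin{proposition}\label{prop:A}
In the setting of Theorem \ref{thm:ode}, if $k$ is not constant then $\trdeg_\C F\ge2$.
\end{proposition}

\begin{proof}
Otherwise $F$ is the function field of a compact Riemann surface, and the nonconstant element $k$ has a pole. A local parameter $s\in F$ at this pole gives an embedding $F\subset\C((s))$. Let $v$ be the order in $s$, so that $v(k)<0$. Put $\varphi=s'\neq0$. The derivation of $F$ agrees with $\varphi\,d/ds$ on $\C(s)$, hence on its algebraic extension $F$. With $r=1-v(\varphi)$ we therefore have
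\[
v(x')\ge v(x)-r\qquad(x\in F).
\]
Put $r_+=\max(r,0)$.

\smallskip
\emph{Step 1: bounds for the orders.} We claim that $v(\mu_j)\ge-r_+$ for all $j$. Call $j$ bad if this fails. If $j$ is not bad, \eqref{eq:mu} gives
\begin{equation}\label{eq:good}
v(k\lambda_j)\ge-2r_+ .
\end{equation}
If $j$ is bad, then $\mu_j'$ and $c$ have larger order than $\mu_j^2$, so $v(k\lambda_j)=2v(\mu_j)$. Moreover, by \eqref{eq:lam},
\[
v(\lambda_j-k)\ge v(\lambda_j)-r-v(\mu_j)>v(\lambda_j).
\]
Thus $\lambda_j$ has the same leading term as $k$, and $v(k)=v(\mu_j)<-r_+$. So if there are $N\ge1$ bad indices, \eqref{eq:good} gives $v(\lambda_j)>v(k)$ for all the other indices. The leading terms in \eqref{eq:trace} then give $N=-3$, which is absurd. This proves the claim.

Summing \eqref{eq:good} over $j$ gives $v(k)\ge-r_+$. Hence $r>0$. The power series $t=\int_0^s ds/\varphi$ has order $r$ and satisfies $t'=1$. Thus $\C((s))=\C((t^{1/r}))$, with derivation $d/dt$. Write $\ord$ for the order in $t$, and $o(t^e)$ for a series of order greater than $e$. We have shown that
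\[
k=\kappa t^{\theta-1}+o(t^{\theta-1}),\qquad \ord\mu_j\ge-1,\qquad \ord\lambda_j\ge-1-\theta,
\]
where $\kappa\ne0$ and $0\le\theta<1$. Let $L_j$ and $M_j$ be the coefficients of $t^{-1}$ in $\lambda_j$ and $\mu_j$.

\smallskip
\emph{Step 2: the case $\theta=0$.} The leading terms of \eqref{eq:trace}--\eqref{eq:k} give
\begin{gather*}
(1+M_j)L_j=\kappa M_j,\qquad (1+M_j)M_j=-\kappa L_j,\\
\textstyle\sum L_j=-3\kappa,\qquad 2+\sum M_j=\kappa^2+\sum L_j^2 .
\end{gather*}
The first equation shows that $1+M_j\ne0$. The first two then give $L_j^2+M_j^2=0$. Therefore
\[
\textstyle 2=\kappa^2-\sum M_j(1+M_j)=\kappa^2+\kappa\sum L_j=-2\kappa^2 .
\]
So $\kappa^2=-1$, and $(1+M_j)^2L_j=-\kappa^2L_j=L_j$. If $L_j\ne0$, then $M_j\neq0$, so $M_j=-2$ and $L_j=2\kappa$. Hence $\sum L_j$ is a nonnegative integer multiple of $\kappa$. This contradicts $\sum L_j=-3\kappa$.

\smallskip
\emph{Step 3: the case $0<\theta<1$.} Suppose that some $\lambda_j$ has leading term $\ell t^e$ with $e<-1$. Then \eqref{eq:lam} gives $M_j=e$. By \eqref{eq:mu}, $k\lambda_j$ has the nonzero leading term $-e(1+e)t^{-2}$. So $e=-1-\theta$ and $\ell=-\theta(1+\theta)/\kappa$. These values do not depend on $j$, so such terms cannot cancel in \eqref{eq:trace}. Since $\ord k>-1$, we conclude that $\ord\lambda_j\ge-1$ for all $j$. Now \eqref{eq:mu} gives $M_j\in\{0,-1\}$.

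If $M_j=0$, then $\lambda_j=o(t^{\theta-1})$. Indeed, if $e=\ord\lambda_j\le\theta-1<0$, the left side of \eqref{eq:lam} has order $e-1$ and the right side has larger order. In particular $L_j=0$.

If $M_j=-1$, write $\mu_j=-t^{-1}+x$ and $\lambda_j=L_jt^{-1}+y$ with $x,y=o(t^{-1})$. Equations \eqref{eq:mu} and \eqref{eq:lam} become
\[
x'+\frac{2x}t-x^2=k\lambda_j+c,\qquad
y'+\frac yt-xy=\frac{k+L_jx}{t}-kx .
\]
If $x$ has leading term $x_0t^e$ with $e>-1$, the first left side has leading term $(e+2)x_0t^{e-1}$. Likewise, a leading term $y_0t^e$ of $y$ gives the leading term $(e+1)y_0t^{e-1}$ in the second. It follows that
\[
x=\frac{\kappa L_j}{1+\theta}\,t^{\theta-1}+o(t^{\theta-1}),\qquad
y=\frac\kappa\theta\Bigl(1+\frac{L_j^2}{1+\theta}\Bigr)t^{\theta-1}+o(t^{\theta-1}).
\]

Let $N\ge0$ be the number of indices with $M_j=-1$. The coefficient of $t^{\theta-1}$ in \eqref{eq:trace} and the coefficient of $t^{\theta-3}$ in \eqref{eq:k} give, respectively,
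\[
\textstyle\sum L_j^2=-(1+\theta)(3\theta+N),\qquad
\sum L_j^2=(\theta-1)(\theta-2)+N(\theta-1).
\]
Subtracting, we get $4\theta^2+2N\theta+2=0$. This is impossible for $\theta>0$.
\end{proof}

\section{The solution lies on an algebraic curve}\label{sec:surface}

\begin{proposition}\label{prop:B}
In the setting of Theorem \ref{thm:ode}, if $k$ is not constant then $\trdeg_\C F\le1$.
\end{proposition}

Throughout this section $k$ is not constant, and $i=\sqrt{-1}$.

\subsection{Reduction to three variables}
Put $b=c/4$, and define $\beta_j,\gamma_j\in\C$ by
\[
\mu_j(0)=-(\beta_j+\gamma_j),\qquad\lambda_j(0)=-i(\beta_j-\gamma_j).
\]
In independent variables $z,w,u$, set
\[
\sigma=1+bzw,\quad q_j=1+\beta_jz+\gamma_jw-bzw,\quad f_j=\frac{q_j}\sigma,\quad Q=\prod_jq_j,\quad P=\prod_jf_j,
\]
and define the rational functions
\begin{equation}\label{eq:hat}
\hat\mu_j=-\sigma\,(u\partial_z+u^{-1}\partial_w)\log f_j,\qquad
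\hat\lambda_j=-i\sigma\,(u\partial_z-u^{-1}\partial_w)\log f_j,
\end{equation}
and $\hat k=-\frac13\sum\hat\lambda_j$. Let $D$ be the vector field given by
\[
Dz=\sigma u,\qquad Dw=\sigma/u,\qquad Du=u\bigl(i\hat k+b(uw-z/u)\bigr).
\]
It describes unit speed curves of geodesic curvature $\hat k$ for the metric $dz\,dw/\sigma^2$ of curvature $c$. Let $\Gamma$ be the germ of its integral curve through $(z,w,u)=(0,0,1)$.

\begin{lemma}\label{lem:lift}
Along $\Gamma$ we have $\hat\lambda_j=\lambda_j$ and $\hat\mu_j=\mu_j$.
\end{lemma}

\begin{proof}
Each $f=f_j$ satisfies $(\sigma^2f_z)_z=(\sigma^2f_w)_w=0$ and $\sigma^2f_{zw}=-2bf$. Put $g_+=\sigma uf_z$ and $g_-=\sigma u^{-1}f_w$. Since
\[
D\log(u/\sigma)=i\hat k-2bz/u,\qquad D\log(u\sigma)=i\hat k+2buw,
\]
we obtain $Dg_\pm=\pm i\hat kg_\pm-2bf$. Thus $g=g_++g_-$ and $h=i(g_+-g_-)$ satisfy
\[
Df=g,\qquad Dg=\hat kh-cf,\qquad Dh=-\hat kg .
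\]
Hence $\hat\mu_j=-g/f$ and $\hat\lambda_j=-h/f$ satisfy \eqref{eq:trace}--\eqref{eq:mu} along $\Gamma$. They have the same initial values as $\mu_j$ and $\lambda_j$, so uniqueness gives the lemma.
\end{proof}

Put $y=u^{-2}$ and
\[
\Phi=\tfrac23\log P-2\log\sigma=\tfrac23\log Q-\bigl(2+\tfrac{2m}3\bigr)\log\sigma .
\]
We only use the derivatives of $\Phi$, which are rational. By \eqref{eq:hat},
\begin{equation}\label{eq:khat}
\hat k=\frac{i\sigma u}{3}\cdot\frac{P_z-yP_w}{P}.
\end{equation}
It follows that on functions of $(z,w,y)$ we have $D=\sigma uX$, where
\[
X=\partial_z+y\,\partial_w+y(\Phi_z-y\Phi_w)\,\partial_y .
\]

Call $q_j$ \emph{split} if $\beta_j\gamma_j=-b$, that is, if $q_j=(1+\beta_jz)(1+\gamma_jw)$. A nonsplit $q_j$ is irreducible and depends on both variables. Every $q_j$ is squarefree. If $b\ne0$, then $\sigma$ is irreducible and does not divide $Q$. We can therefore write
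\begin{equation}\label{eq:residues}
d\Phi=\sum_\pi\rho_\pi\frac{d\pi}\pi,\qquad \rho_\pi>0\ \text{ for }\pi\mid Q,\qquad\rho_\sigma<0\ \text{ if }b\ne0,
\end{equation}
where $\pi$ runs over the distinct irreducible factors of $\sigma Q$ in $\C[z,w]$.

\subsection{The cubic constraint}
Differentiating \eqref{eq:trace} twice by means of \eqref{eq:lam} and \eqref{eq:mu} gives
\begin{align*}
-3k'&=\textstyle\sum(\lambda_j-k)\mu_j,\\
-3k''&=\textstyle2\sum(\lambda_j-k)\mu_j^2+k\sum\lambda_j^2+3k^3-(m+3)ck-k'\sum\mu_j .
\end{align*}
So, as in \cite[Lemma 5.1]{KU}, equation \eqref{eq:k} is equivalent to $\E(\lambda,\mu)=0$, where
\begin{align*}
\E&=\E_3-\tfrac32\bigl((m+3)c+3a\bigr)k,\\
\E_3&=\textstyle3\sum(\lambda_j-k)\mu_j^2-\bigl(\sum\mu_j\bigr)\sum(\lambda_j-k)\mu_j+6k\sum\lambda_j^2+9k^3 .
\end{align*}
Suppose $N$ of the pairs $(\lambda_j,\mu_j)$ equal $(L,M)$ and the others are zero. Then
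$\E_3=\frac N3L\bigl((9-N^2)M^2-N(N+6)L^2\bigr)$. In particular,
\begin{equation}\label{eq:nullvalue}
\E_3=-N(2N+3)L^3\qquad\text{if }M^2=-L^2 .
\end{equation}

We have $\hat\mu_j=-\sigma u(\partial_z+y\partial_w)\log f_j$ and $\hat\lambda_j=-i\sigma u(\partial_z-y\partial_w)\log f_j$. Hence
\[
\E(\hat\lambda,\hat\mu)=(\sigma u)^3C,\qquad C=C_0+C_1y+C_2y^2+C_3y^3,\qquad(\sigma Q)^3C_l\in\C[z,w].
\]
By Lemma \ref{lem:lift}, $C$ vanishes on $\Gamma$.

\begin{lemma}\label{lem:cubic}
Let $\pi$ be an irreducible factor of $Q$. Then $\ord_\pi C_l\ge-3$ for all $l$. If $\pi_z\ne0$ then $\ord_\pi C_0=-3$, and if $\pi_w\ne0$ then $\ord_\pi C_3=-3$. In particular $C\ne0$.
\end{lemma}

\begin{proof}
The derivatives of $\log f_j$ have at most simple poles along $\pi$, which gives the first claim. The linear part of $\E$ contributes only to $C_1$ and $C_2$. So $-C_0$ is the value of $\E_3$ at the pairs $(i\,\partial_z\log f_j,\ \partial_z\log f_j)$. For the $N\ge1$ indices with $\pi\mid q_j$, the function $\partial_z\log f_j-\pi_z/\pi$ is regular along $\pi$. For the other indices, $\partial_z\log f_j$ is regular along $\pi$. By \eqref{eq:nullvalue},
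\[
\pi^3C_0\equiv N(2N+3)(i\pi_z)^3\pmod\pi ,
\]
and this is nonzero if $\pi_z\ne0$. The proof for $C_3$ is the same. Finally, $Q$ has an irreducible factor: otherwise $b=\beta_j=\gamma_j=0$ for all $j$, and $k=0$.
\end{proof}

\subsection{An invariant surface}
Assume from now on, for a contradiction, that $\trdeg_\C F\ge2$.

The polynomials in $\C[z,w,y]$ that vanish on $\Gamma$ form a prime ideal. It is nonzero, since it contains $(\sigma Q)^3C$. By Lemma \ref{lem:lift} and our assumption, the quotient ring has transcendence degree at least two. So the ideal has height one and is generated by an irreducible polynomial
\[
R=R_0+R_1y+\dots+R_dy^d,\qquad R_l\in\C[z,w],\quad R_d\ne0 .
\]
The function $XR$ vanishes on $\Gamma$. If $d=0$, then $R$ divides $R_z+yR_w$, hence both $R_z$ and $R_w$, which is impossible. So $d\ge1$, and the $R_l$ have no common factor. Also $R_0\ne0$, because $y$ does not vanish on $\Gamma$. Since $\sigma Q\cdot XR$ is a polynomial of degree at most $d+1$ in $y$,
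\begin{equation}\label{eq:darboux}
XR=(\Lambda_0+\Lambda_1y)R,\qquad\sigma Q\Lambda_0,\ \sigma Q\Lambda_1\in\C[z,w].
\end{equation}

We shall use a symmetry. The substitution $\lambda_j\mapsto-\lambda_j$, $k\mapsto-k$ preserves \eqref{eq:trace}--\eqref{eq:k}. In our construction it exchanges $\beta_j$ with $\gamma_j$, $z$ with $w$, and $u$ with $1/u$. It replaces $R_l(z,w)$ by $R_{d-l}(w,z)$.

We shall also expand the roots of $R$ along certain curves. Let $\pi$ be a nonsplit $q_j$, or let $\pi=\sigma$ with $b\neq0$. Then $\pi$ has degree one in $z$, so $\C(z,w)=\C(w)(\pi)$. Embed this field in the algebraically closed field of Puiseux series in $\pi$ with coefficients in $\overline{\C(w)}$. The partial derivatives extend to this field as
\[
\partial_z=\pi_z\,\partial_\pi,\qquad\partial_w=\pi_w\,\partial_\pi+\partial^0,
\]
where $\partial^0$ differentiates the coefficients with respect to $w$. Both $\pi_z$ and $\pi_w$ have order zero. Denote their constant terms by $\bar\pi_z$ and $\bar\pi_w$.

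In this field $R$ has $d$ distinct nonzero roots. For each root $Y$, differentiate $R(z,w,Y)=0$ and use \eqref{eq:darboux} and $R_y(z,w,Y)\ne0$. This gives
\begin{equation}\label{eq:root}
Y_z+YY_w=Y(\Phi_z-Y\Phi_w).
\end{equation}
By \eqref{eq:residues}, the leading terms of $\Phi_z$ and $\Phi_w$ are $\rho_\pi\bar\pi_z/\pi$ and $\rho_\pi\bar\pi_w/\pi$.

\begin{lemma}\label{lem:extreme}
$R_0\in\C[w]$ and $R_d\in\C[z]$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $R_0$. Suppose that $\pi$ is an irreducible factor of $R_0$ with $\pi_z\ne0$. Setting $y=0$ in \eqref{eq:darboux} gives $\Lambda_0=\partial_zR_0/R_0$, which has a pole along $\pi$. So $\pi$ divides $\sigma Q$.

Suppose $\pi\mid Q$. Since $C$ vanishes on $\Gamma$, we have $C=RG$ with $G=\sum G_ly^l\in\C(z,w)[y]$. The $R_l$ have no common factor, so Gauss's lemma and Lemma \ref{lem:cubic} give $\ord_\pi G_l\ge-3$ for all $l$. Then $\ord_\pi C_0=\ord_\pi(R_0G_0)\ge-2$, contradicting Lemma \ref{lem:cubic}.

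So $b\ne0$ and we may take $\pi=\sigma$. Write $R=R_0\prod_Y(1-y/Y)$, the product being over the roots. If all roots had order at most zero, $\sigma$ would divide every $R_l$. Hence some root $Y$ has order $e>0$. The coefficient of $\sigma^{e-1}$ in \eqref{eq:root} gives $e=\rho_\sigma<0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:degreeone}
If some $q_j$ is nonsplit, then $d=1$.
\end{lemma}

\begin{proof}
Take $\pi=q_j$. By Lemma \ref{lem:extreme}, $\pi$ divides neither $R_0$ nor $R_d$, so every root $Y$ has order zero. Then $Y_z$ and $Y_w$ have order greater than $-1$. The coefficient of $\pi^{-1}$ in \eqref{eq:root} shows that the constant term of $Y$ is $Y_0=\bar\pi_z/\bar\pi_w$. It is the same for all roots.

Suppose $Y\ne\widetilde Y$ are two roots. Then $W=Y-\widetilde Y$ has order $e>0$, and \eqref{eq:root} gives
\[
W_z+YW_w+W\widetilde Y_w=W\bigl(\Phi_z-(Y+\widetilde Y)\Phi_w\bigr).
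\]
The coefficient of $\pi^{e-1}$ yields $e(\bar\pi_z+Y_0\bar\pi_w)=\rho_\pi(\bar\pi_z-2Y_0\bar\pi_w)$. Thus $2e=-\rho_\pi<0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:B}}
By Lemma \ref{lem:extreme}, the coefficients of $y^0$ and $y^{d+1}$ in \eqref{eq:darboux} give $\Lambda_0=0$ and $\Lambda_1=-d\cdot\Phi_w$. The coefficient of $y$ then reads
\begin{equation}\label{eq:Z}
\partial_zR_1+\partial_wR_0+Z\Phi=0,\qquad\text{where }Z=R_1\,\partial_z+d\cdot R_0\,\partial_w .
\end{equation}
In particular $Z\Phi$ is a polynomial. By \eqref{eq:residues},
\begin{equation}\label{eq:tangent}
\pi\mid Z\pi\quad\text{for every irreducible factor $\pi$ of $\sigma Q$.}
\end{equation}

Let $z\to\infty$ with $w$ generic. Then $\Phi_w=O(1)$ and $\Phi_z=\rho/z+O(z^{-2})$, where $\rho=-2$ if $b\ne0$ and $\rho=\frac23\deg_zQ\ge0$ if $b=0$. If $e=\deg_zR_1\ge2$, the coefficient of $z^{e-1}$ in \eqref{eq:Z} gives $e+\rho=0$. Therefore
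\begin{equation}\label{eq:degree}
\deg_zR_1\le2\ \text{ if }b\ne0,\qquad\deg_zR_1\le1\ \text{ if }b=0 .
\end{equation}

\smallskip
\emph{Case 1: some $q_j$ is nonsplit.} Then $d=1$, $R_0=R_0(w)$ and $R_1=R_1(z)$. Equation \eqref{eq:Z} becomes
\begin{equation}\label{eq:ZP}
\frac23\,\frac{ZP}P=\frac{2Z\sigma}\sigma-R_1'(z)-R_0'(w).
\end{equation}
We claim that $ZP=0$.

Suppose $b\ne0$. By \eqref{eq:tangent}, $Z\sigma=b(wR_1+zR_0)$ vanishes for $w=-1/(bz)$. Hence $R_1(z)=bz^2R_0(-1/(bz))$. As $R_1$ is a polynomial, there are constants $r_0,r_1,r_2$ with
\[
R_0=r_0+r_1w+r_2w^2,\qquad R_1=br_0z^2-r_1z+r_2/b .
\]
Then $Z\sigma=(br_0z+r_2w)\sigma$, and the right side of \eqref{eq:ZP} vanishes.

Suppose $b=0$. By \eqref{eq:degree} and symmetry, $R_0$ and $R_1$ have degree at most one. For a nonsplit $q_j$ we have $\beta_j\gamma_j\ne0$, and \eqref{eq:tangent} gives $\beta_jR_1+\gamma_jR_0=rq_j$ with $r\in\C$. So $R_1'=R_0'=r$. By \eqref{eq:tangent} again, $Zq_l=rq_l$ for every nonconstant $q_l$. Hence $ZP=r(\deg Q)P$, and \eqref{eq:ZP} reads $\frac23r\deg Q=-2r$. So $r=0$, which proves the claim.

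On $\Gamma$ we have $R_1y=-R_0$. Thus \eqref{eq:khat} gives $R_1k=\frac{i\sigma u}3\,ZP/P=0$ on $\Gamma$. Since $R$ does not divide $R_1$, the function $R_1$ is not identically zero on $\Gamma$. Hence $k=0$, a contradiction.

\smallskip
\emph{Case 2: every $q_j$ is split.} We claim that the domain $\mathcal A=\C[\hat\lambda,\hat\mu]\subset\C(z,w,u)$ has transcendence degree at most two. For split $q_j$,
\[
\sigma\,\partial_z\log f_j=\beta_j\frac{1+\gamma_jw}{1+\beta_jz},\qquad
\sigma\,\partial_w\log f_j=\gamma_j\frac{1+\beta_jz}{1+\gamma_jw},
\]
so that $\hat\lambda_j^2+\hat\mu_j^2=4\beta_j\gamma_j$ is constant. A constant $q_j$ gives $\hat\lambda_j=\hat\mu_j=0$. So the claim holds whenever there are at most two distinct nonconstant polynomials among the $q_j$. Note also that, by \eqref{eq:tangent}, $1+\beta_jz$ divides $R_1$ for every $j$.

Suppose $b\ne0$. Then $R_1\ne0$, since otherwise $\sigma$ would divide $zR_0(w)$ by \eqref{eq:tangent}. All $\beta_j$ are nonzero, and by \eqref{eq:degree} they take at most two values. Since $\gamma_j=-b/\beta_j$, there are at most two distinct $q_j$.

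Suppose $b=0$, so that $\beta_j\gamma_j=0$ for all $j$. If all $\gamma_j$ vanish then $\mathcal A\subset\C(z,u)$, and if all $\beta_j$ vanish then $\mathcal A\subset\C(w,u)$. In both cases the claim holds. Otherwise $\Phi_w$ is a rational function of $w$ with a positive residue. Then $R_1\ne0$, for otherwise \eqref{eq:Z} would give $R_0'/R_0=-d\cdot\Phi_w$, whereas $R_0'/R_0$ has no negative residue. By \eqref{eq:degree}, the nonzero $\beta_j$ are all equal. By symmetry, so are the nonzero $\gamma_j$. Again there are at most two distinct nonconstant $q_j$, and the claim is proved.

Restriction to $\Gamma$ maps $\mathcal A$ onto $\C[\lambda,\mu]$. The kernel contains $\E(\hat\lambda,\hat\mu)$, which is nonzero by Lemma \ref{lem:cubic}. Hence $\trdeg_\C F\le1$, contrary to our assumption.

\smallskip
This proves Proposition \ref{prop:B}. Together with Proposition \ref{prop:A}, it proves Theorem \ref{thm:ode}. \qed

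\section{Proof of the geometric results}\label{sec:geometry}

With $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, the Codazzi and Gauss equations are $(\nabla_XA)Y=(\nabla_YA)X$ and
\[
R(X,Y)Z=K\bigl(\ip YZX-\ip XZY\bigr)+\varepsilon\bigl(\ip{AY}ZAX-\ip{AX}ZAY\bigr).
\]
The Codazzi equation gives $\overline\Delta\nu=-\nabla\tau-\varepsilon(\tr A^2)\nu$, and so
\[
\overline\Delta(\tau\nu)=(\Delta\tau-\varepsilon\tau\tr A^2)\nu-2A\nabla\tau-\tau\nabla\tau .
\]
Put $k=-\tau/2$. Then \eqref{eq:main} is equivalent to
\begin{equation}\label{eq:pde}
A\nabla k=k\nabla k,\qquad\Delta k=k(\varepsilon\tr A^2-\alpha).
\end{equation}

\subsection{The gradient is null}
In the Riemannian case, the reduction in the next proof is that of \cite{KU}, written in the matrix form used in \cite{W}. We do not assume that $A$ is diagonalizable.

\begin{proposition}\label{prop:nonnull}
If \eqref{eq:pde} holds, then $\ip{\nabla k}{\nabla k}=0$ everywhere.
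\end{proposition}

\begin{proof}
Otherwise, on some open set, $\nabla k$ is a nonzero multiple of a unit field $T$ with $\ip TT=\delta=\pm1$. We have $AT=kT$ and $k':=Tk\ne0$. If $n=1$, then $k=\tau=-2k$, which is absurd. So let $m=n-1\ge1$.

On $T^\perp=\ker dk$ define $L=A|_{T^\perp}$ and $BY=-\nabla_YT$. Both operators are self-adjoint, and $\tr L=-3k$. For $Y\perp T$, the Codazzi equation gives
\begin{equation}\label{eq:codazzi}
(\nabla_TA)Y=(\nabla_YA)T=(L-k)BY .
\end{equation}
Since $\nabla_TA$ is self-adjoint, $LB=BL$. For the same reason, $(\nabla_TA)T=k'T+(k-L)\nabla_TT$ is orthogonal to $T^\perp$. Hence
\begin{equation}\label{eq:accel}
(L-k)\nabla_TT=0 .
\end{equation}
Along any integral curve of $T$, choose a frame of $T^\perp$ that is parallel for the projected connection. Then \eqref{eq:codazzi} reads $L'=(L-k)B$.

Suppose that $L-k$ is singular on an interval of this curve. On a subinterval its generalized kernel has constant dimension $p\ge1$, and the spectral projection $\Pi$ onto it is smooth. It commutes with $L$ and $B$. From $\Pi'=\Pi\Pi'+\Pi'\Pi$ and $\Pi\Pi'\Pi=0$ we get $\tr((L-k)\Pi')=0$. Differentiating $\tr((L-k)\Pi)=0$ therefore gives
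\[
pk'=\tr\bigl((L-k)B\Pi\bigr)=0,
\]
because $(L-k)B\Pi$ is nilpotent. This contradicts $k'\ne0$. So $L-k$ is invertible on a dense set, and \eqref{eq:accel} gives $\nabla_TT=0$.

For $Y\perp T$ we now have $R(T,Y)T=(B^2-B')Y$. By the Gauss equation this equals $-\delta(K+\varepsilon kL)Y$. Also $\Delta k=\operatorname{div}(\delta k'T)=\delta(k''-k'\tr B)$. Thus, along an integral curve,
\begin{gather}
L'=(L-k)B,\qquad B'=B^2+\delta\varepsilon kL+\delta K,\label{eq:matrix}\\
k''-k'\tr B=k\bigl(\delta\varepsilon(k^2+\tr L^2)-\delta\alpha\bigr).\notag
\end{gather}
The commuting matrices $L(0)$ and $B(0)$ are upper triangular in a common complex basis. By uniqueness for \eqref{eq:matrix}, with $k$ regarded as a given function, $L$ and $B$ remain upper triangular in that basis.

Choose $\omega\in\C$ with $\omega^2=\delta\varepsilon$. The diagonal entries $\lambda_j$ of $\omega L$ and $\mu_j$ of $B$ satisfy \eqref{eq:trace}--\eqref{eq:k}, with $\omega k$ in place of $k$, $c=\delta K$ and $a=\delta\alpha$. By Theorem \ref{thm:ode}, $k'=0$. This is a contradiction.
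\end{proof}

If the induced metric is definite, this already shows that $M$ is CMC. The next subsection is needed only for indefinite metrics.

\subsection{The gradient vanishes}

\begin{proposition}\label{prop:null}
If \eqref{eq:pde} holds, then $\nabla k=0$.
\end{proposition}

\begin{proof}
Otherwise there is an open set on which $k\ne0$ and $\xi=\nabla k\ne0$. By Proposition \ref{prop:nonnull}, $\ip\xi\xi=0$. The Hessian $SX=\nabla_X\xi$ is self-adjoint, and $S\xi=\frac12\nabla\ip\xi\xi=0$. Put $J=A-k$, so that $J\xi=0$. Let $\Xi$ be the operator $X\mapsto\ip X\xi\xi$.

Differentiating $A\xi=k\xi$ and using the Codazzi equation and $\xi k=0$, we get
\begin{equation}\label{eq:Jprime}
\nabla_\xi J=\nabla_\xi A=-JS+\Xi .
\end{equation}
The left side is self-adjoint, so $AS=SA$. The Ricci identity and the Gauss equation give
\begin{equation}\label{eq:ricci}
(\nabla_XS)Y-(\nabla_YS)X=R(X,Y)\xi=(K+\varepsilon kA)\bigl(\ip Y\xi X-\ip X\xi Y\bigr).
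\end{equation}
Taking $X=\xi$ and using $(\nabla_YS)\xi=-S^2Y$, we obtain
\begin{equation}\label{eq:Sprime}
\nabla_\xi S=-S^2+(K+\varepsilon k^2)\,\Xi .
\end{equation}

\emph{Step 1: $S$ is nilpotent.} For every polynomial $G$ in $J$ and $S$ we have $\tr(\Xi G)=\ip{G\xi}\xi=0$. So \eqref{eq:Jprime} and \eqref{eq:Sprime} give
\[
\xi(\tr S^l)=-l\tr S^{l+1},\qquad\xi\bigl(\tr(J^2S^l)\bigr)=-(l+2)\tr(J^2S^{l+1})\qquad(l\ge0).
\]
Since $\tr J=-(n+2)k$, the second equation in \eqref{eq:pde} says that $\tr S-\varepsilon k\tr J^2$ is a polynomial in $k$. Applying $\xi$ to this $l$ times yields
\[
\tr S^{l+1}=(l+1)\,\varepsilon k\tr(J^2S^l)\qquad(l\ge1).
\]
Fix a point. For each nonzero complex eigenvalue $s$ of $S$, let $m_s\ge1$ be its algebraic multiplicity, and let $b_s$ be the trace of $J^2$ on its generalized eigenspace. As $J$ and $S$ commute,
\[
\sum_{s\ne0}\bigl(m_ss-(l+1)\varepsilon kb_s\bigr)s^l=0\qquad(l\ge1).
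\]
The sequences $(s^l)_{l\ge1}$ and $((l+1)s^l)_{l\ge1}$, for distinct nonzero $s$, are linearly independent. Hence $m_ss=0$ for each such $s$, so there is none. Thus $S$ is nilpotent. In particular $\Delta k=\tr S=0$, and \eqref{eq:pde} gives
\begin{equation}\label{eq:normA}
\varepsilon\tr A^2=\alpha .
\end{equation}

\emph{Step 2: the divergence of $AS-SA$.} Shrink the open set so that all powers of $S$ have constant rank. In a parallel frame along any curve, the nilpotent matrix $S$ then stays in one conjugacy class. So for each $Y$ there is an endomorphism $V$ with $\nabla_YS=[S,V]$, and
\[
\tr(A\nabla_YS)=\tr([A,S]V)=0 .
\]
The operator $AS$ is nilpotent, so $\tr(AS)=0$. Hence $\tr(S\nabla_YA)=0$ as well.

Differentiating $AS=SA$ gives
\[
(\nabla_XA)SY+A(\nabla_XS)Y-(\nabla_XS)AY-S(\nabla_XA)Y=0 .
\]
Fix $Y$ and take the trace in $X$. By the Codazzi equation, the first term contributes $(SY)\tau=-2\ip{SY}\xi=0$, and the last contributes $-\tr(S\nabla_YA)=0$. Put $U=K+\varepsilon kA$. By \eqref{eq:ricci} and $\tr(A\nabla_YS)=\tr\nabla_{AY}S=0$, the traces of $X\mapsto A(\nabla_XS)Y$ and $X\mapsto(\nabla_XS)AY$ are
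\[
\ip Y\xi\tr(AU)-\ip{AUY}\xi\qquad\text{and}\qquad k\ip Y\xi\tr U-\ip{UAY}\xi .
\]
These must be equal. Choosing $Y$ with $\ip Y\xi\ne0$, and using $\tr A=-2k$ and \eqref{eq:normA}, we find
\[
0=\tr\bigl((A-k)(K+\varepsilon kA)\bigr)=k\bigl(2\varepsilon k^2+\alpha-(n+2)K\bigr).
\]
So $k$ is locally constant on our open set, contradicting $\xi\ne0$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:null}, a hypersurface satisfying \eqref{eq:main} is CMC. For a CMC hypersurface, \eqref{eq:pde} reduces to $\tau(\varepsilon\tr A^2-\alpha)=0$. Since $M$ is connected, $\tau$ vanishes everywhere or nowhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
The first statement is Theorem \ref{thm:main} with $\varepsilon=K=1$ and $\alpha=n$. By the Gauss equation the scalar curvature is $n(n-2)+\tau^2$, which is constant.

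Let $\kappa_1,\dots,\kappa_n$ be the principal curvatures. The Simons formula for CMC hypersurfaces of $\Sp^{n+1}$ \cite{NS} is
\[
\tfrac12\Delta|A|^2=|\nabla A|^2+\sum_{j<l}(\kappa_j-\kappa_l)^2(1+\kappa_j\kappa_l).
\]
Its left side vanishes. If the sectional curvatures $1+\kappa_j\kappa_l$ are nonnegative, then $\nabla A=0$, and any two distinct principal curvatures have product $-1$. So $M$ is locally a hypersphere, or a standard product of two spheres with principal curvatures $\kappa$ and $-1/\kappa$ of multiplicities $p$ and $n-p$. In the first case $|A|^2=n$ gives $A=\pm\mathrm{Id}$. In the second it gives $\kappa^2=1$ or $\kappa^2=(n-p)/p$, and the latter means that $M$ is minimal. This leaves exactly the examples \eqref{eq:examples}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:minimal}]
If $M$ were not minimal, Theorem \ref{thm:main} would give $\tr A^2=\varepsilon nK\le0$. The eigenvalues of $A$ are real, so they would all vanish. Then $\tau=0$, a contradiction.
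\end{proof}

\end{document}
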